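\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remarkk}[thm]{Remark}
\newenvironment{remark}{\begin{remarkk} \em}{\end{remarkk}}

\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbf}{\mathbb{F}_2}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cv}{\mathcal{V}}

\title{Four-Fold Coverings of the Four-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Iori and Piergallini proved that every closed oriented 4-manifold is a
simple 5-fold covering of $S^4$ branched over an embedded surface, and
asked whether the fifth sheet is needed. We show that it is.

The symmetric square of a surface of genus 3 is not a simple 4-fold
covering branched over an embedded surface. In genus $g\ge3$, an immersed
branch surface must have at least $2g-2$ double points. We also construct
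a 4-manifold that is not a covering of degree at most 4 branched over an
embedded surface, simple or otherwise.

In the other direction, every closed oriented 4-manifold is
$\bbz[1/2]$-homology cobordant to a simple 4-fold covering branched over
an embedded surface.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}
In 1974 Hilden~\cite{hilden} and Montesinos~\cite{mont1} showed that every
closed oriented 3-manifold is a simple 3-fold covering of $S^3$ branched
over a knot. The corresponding problem in dimension four, with a surface
as branch set, was raised by Montesinos~\cite{mont2}; see also
\cite[Problem 4.113]{kirby}. Berstein and Edmonds~\cite{be} proved that
the degree of a branched covering of a sphere is at least the rational cup
length of the covering manifold, so the 4-torus requires four sheets.
Piergallini~\cite{pier} showed that four sheets always suffice if the
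branch surface may have transverse double points, called nodes. Iori and
Piergallini~\cite{ip} removed the nodes by adding a fifth sheet, and asked
whether that sheet is really needed. To our knowledge the question has
remained open. In this paper we prove that the fifth sheet is needed.

A simple 4-fold covering is the same thing as a homomorphism of the group
of the branch surface onto $S_4$ that takes meridians to transpositions.
It is thus a peripherally specified homomorph, of the kind studied by
Edmonds and Livingston~\cite{el} for classical knots and by Kim~\cite{kim}
for virtual knots. Kim realizes all possible longitudes by one device. The
conjugating word of a Wirtinger relator is multiplied by a word whose
image commutes with that of the meridian, so that the group changes while
the representation survives.

We first make a similar change to the relators of a tube joining two nodes.
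The tube changes the covering manifold by two surgeries, and the inserted
word controls the surgery curves. We find that the nodes can always be
removed without changing the $\bbz[1/2]$-homology cobordism class of the
manifold. In particular, the rational cohomology ring gives no
obstruction. The construction does leave a determinant equal to $2$, and
the rest of the paper shows that no other construction can avoid this
defect in general.

For this we pass to a second homomorph with the same kind of meridians,
by composing with $S_4\to S_3$. A 4-fold covering $M$ then has a companion
3-fold covering $Y$, its cubic resolvent. For Riemann surfaces this is the
construction of Recillas~\cite{recillas}. If the covering is simple and
has no nodes, then $Y$ has the same signature as $M$, and its second Betti
number is at most the second mod~2 Betti number of $M$. On the other hand,
the products of one-dimensional classes of $M$ reappear in $H^2(Y)$ with
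their intersection numbers multiplied by $-2$. The change of sign is the
obstruction. The computation of products is in the spirit of~\cite{be},
and the comparison of a signature with a mod~2 Betti number goes back to
Massey~\cite{massey} and Rokhlin~\cite{rokhlin}.

We end with examples. For $g\ge3$, every simple 4-fold covering of $S^4$
by the symmetric square of a surface of genus $g$ has at least $2g-2$
nodes. By combining many copies of the genus 3 example we obtain a
manifold that needs five sheets over an embedded surface even when
arbitrary monodromy is allowed.

\section{Branched coverings}
\label{sec:coverings}
\subsection{Branch surfaces}
We work in the smooth category. The results hold equally for PL
4-manifolds and locally flat PL surfaces, since these can be smoothed.
Throughout, $M$ is a closed connected oriented 4-manifold. We write
$\sigma$ for the signature, $b^+$ and $b^-$ for the indices of the real
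intersection form, and $\beta_i$ for the dimension of $H^i(\ ;\bbf)$.

A \emph{nodal surface} $F\subset S^4$ is an immersed closed surface whose
only singularities are transverse double points, its \emph{nodes}. It need
not be connected or orientable. The group $\Pi_F=\pi_1(S^4\setminus F)$ is
generated by meridians. The normal Euler number of an embedded surface $C$
is denoted by $e(C)$. It vanishes if $C\subset S^4$ is orientable, and
Massey~\cite{massey} proved that for every closed surface embedded in
$S^4$
\begin{equation}
\label{eq:massey}
|e(C)|\le 2\beta_1(C).
\end{equation}

\subsection{Monodromy}
A transitive representation $\rho\colon\Pi_F\to S_d$ determines a covering
of $S^4\setminus F$. Its completion is a \emph{$d$-fold covering branched
over $F$}, and every connected branched covering with branch set $F$
arises in this way~\cite{fox}. We discard components of $F$ whose
meridians map to the identity. For $x\in S^4$, let $H_x\subset S_d$ be the
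image of the fundamental group of the complement of $F$ in a small ball
about $x$. It is defined up to conjugacy, and the points over $x$
correspond to its orbits.

The covering is \emph{simple} if all meridians map to transpositions. We
allow nodes only for simple coverings. The two meridians at a node are the
meridian and longitude of a small torus, so their images commute. Equal
transpositions would produce a cone on $\bbr P^3$ in the covering space.
As we want a manifold, the two transpositions are always disjoint.
Covering spaces are oriented by pulling back an orientation of $S^4$.

\subsection{Split spheres}
\label{sub:split}
Let $S$ be an unknotted 2-sphere in a ball $D$ disjoint from $F$. Then
$\Pi_{F\cup S}=\Pi_F*\langle s\rangle$, where $s$ is a meridian of $S$,
and we may send $s$ to any transposition $(ij)$. The two balls over $D$ in
sheets $i$ and $j$ are replaced by $S^3\times I$, so $M$ becomes
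$M\#(S^1\times S^3)$. If instead $j=d+1$ is a new sheet, $M$ becomes
$M\#S^4=M$. Hence the degree can be raised without changing $M$ or
creating nodes. From now on $d=4$.

\subsection{Associated coverings}
Through $\rho$, every finite $S_4$-set determines a branched covering of
$S^4$, possibly disconnected. Besides $M$ we use three of them.

The 24 orderings of $\{1,2,3,4\}$ give a closed oriented manifold
$\widehat M$. Its projection has local models $(z,w)\mapsto(z^m,w)$ and,
at a node, $(z,w)\mapsto(z^2,w^2)$. The group $S_4$ acts smoothly on
$\widehat M$, preserving orientation, with quotient $S^4$ and with
stabilizers conjugate to the groups $H_x$. We have $M=\widehat M/S_3$.

The three partitions $12|34$, $13|24$, $14|23$ give the \emph{cubic
resolvent} $Y=\widehat M/D_4$, where $D_4$ is the stabilizer of $12|34$
and has order 8. If there are no nodes, $Y$ is a closed oriented manifold.
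In all cases $H^*(Y;\bbr)$ is the $D_4$-invariant part of
$H^*(\widehat M;\bbr)$, so $Y$ has a nondegenerate real intersection form.

The six two-element subsets give a covering $\widetilde Y$. Taking
complements defines an involution $\iota$ of $\widetilde Y$ with quotient
$Y$.

\begin{lem}
\label{lem:branch}
The branch points of $\widetilde Y\to Y$ lying over $x\in S^4$ are as
follows. There are none if $H_x$ fixes a letter, and there is one if $x$
is a node. If $H_x=\langle(12)(34)\rangle$, they are the points $13|24$
and $14|23$. If $H_x=\langle(1234)\rangle$, they are both points of $Y$
over $x$.
\end{lem}

\begin{proof}
A point of $\widetilde Y$ is fixed by $\iota$ exactly when the
corresponding $H_x$-orbit contains a subset together with its complement.
This is impossible if $H_x$ fixes a letter. For
$H_x=\langle(12),(34)\rangle$ the only such orbit is $\{13,14,23,24\}$.
For $\langle(12)(34)\rangle$ they are $\{13,24\}$ and $\{14,23\}$. For
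$\langle(1234)\rangle$ they are $\{13,24\}$ and $\{12,23,34,14\}$.
\end{proof}

The next fact is known; compare~\cite{ip}.

\begin{prop}
\label{prop:even}
A simple 4-fold covering has an even number of nodes.
\end{prop}

\begin{proof}
Let there be $k$ nodes. Over a node, the orbits of two-element subsets are
two fixed points and one free orbit. So $\widetilde Y$ is a manifold, and
$\iota$ has exactly $k$ fixed points, near which it is $-1$. Remove
invariant balls about them and divide by $\iota$. We obtain a compact
manifold bounded by $k$ copies of $\bbr P^3$, with a class in
$H^1(\ ;\bbf)$ that restricts to the generator on each copy. The cube of
this class evaluates to $k$ modulo 2 on the boundary, so $k$ is even.
\end{proof}

\section{Realization}
\label{sec:realization}
The two known representation theorems are the following.

\begin{thm}
\emph{\cite{pier}} \label{thm:pier}
Every $M$ is a simple 4-fold covering of $S^4$ branched over a nodal
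surface.
\end{thm}

\begin{thm}
\emph{\cite{ip}} \label{thm:ip}
Every $M$ is a simple 5-fold covering of $S^4$ branched over an embedded
surface.
\end{thm}

With four sheets and no nodes we can realize every manifold away from the
prime 2.

\begin{thm}
\label{thm:realization}
Every $M$ is $\bbz[1/2]$-homology cobordant to a simple 4-fold covering of
$S^4$ branched over an embedded surface.
\end{thm}

Singular points of branch sets are also removed in pairs
in~\cite{pier,ip}. The freedom that we use in choosing the path between
them resembles that of~\cite{kim}.

\subsection{Tubes between nodes}
\label{sub:tubes}
Let $p$ and $q$ be nodes of a simple 4-fold covering. Take the base point
near $p$, and number the sheets so that the meridians at $p$ map to $(12)$
and $(34)$. Call an arc $\gamma$ from $p$ to $q$, otherwise disjoint from
$F$, \emph{admissible} if the meridians at $q$, joined to the base point
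along $\gamma$, also map to $(12)$ and $(34)$. A transitive group
generated by transpositions is all of $S_4$, so admissible arcs exist.

A regular neighborhood $D$ of an admissible arc meets $F$ in four disks,
bounded by a split union of two Hopf links. The unoriented Hopf link is
isotopic to its mirror image by an isotopy preserving each component. We
can therefore write $D=B^3\times[-1,1]$ with
$F\cap\partial D=L\times\{\pm1\}$, where $L$ is a Hopf link and the two
copies of each component carry the same transposition. Replace the four
disks by $L\times[-1,1]$. This removes $p$ and $q$, and the covering over
the complement of $D$ extends to a simple covering branched over the new
surface.

Over $D$, sheets 1 and 2 originally form the double covering of a ball
branched over two trivial disks. This is $S^1\times B^3$, and its core
$c_{12}$ is the union of the two lifts of $\gamma$ to these sheets.
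Afterwards they form the double covering branched over
$(\text{unknot})\times[-1,1]$, which is $S^2\times B^2$. The same holds
for sheets 3 and 4. Thus the covering manifold changes by surgery on two
circles $c_{12}$ and $c_{34}$.

The tube identifies the meridians at $q$, up to inversion, with conjugates
of those at $p$, and $\gamma$ is the conjugating word. For any
$w\in\ker\rho$ the path $w\gamma$ is homotopic to another admissible arc.
We use $w$ to adjust the two circles.

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
By Theorem~\ref{thm:pier} and Proposition~\ref{prop:even}, it suffices to
remove two nodes by a $\bbz[1/2]$-homology cobordism. Choose an admissible
arc $\gamma$ between them and loops $x,y\in\Pi_F$ with $\rho(x)=(23)$ and
$\rho(y)=(24)$. Away from these, add two split spheres whose meridians $s$
and $t$ map to $(23)$ and $(24)$. The covering manifold becomes
$M_1=M\#2(S^1\times S^3)$. Let $h,h'$ be the basis of $H_1(M_1)/H_1(M)$
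given by passing through the first new handle from sheet 2 to sheet 3, and
through the second from sheet 2 to sheet 4.

The word $w=sx^{-1}ty^{-1}$ has trivial monodromy. Its lifts starting in
sheets $1,2,3,4$ represent
$$0,\qquad h+h',\qquad -h,\qquad -h'.$$
Attach the tube along $w\gamma$. The lifts of $\gamma$ miss the new
handles, so modulo $H_1(M)$
$$c_{12}=-h-h',\qquad c_{34}=-h+h'.$$
The new covering manifold $M'$ is joined to $M$ by an oriented cobordism
$W$ with two 1-handles and two 2-handles. The boundary map of the relative
chain complex has determinant $\pm2$. Hence $H_*(W,M;\bbz[1/2])=0$, and
$H_*(W,M';\bbz[1/2])=0$ by duality.
\end{proof}

\begin{remark}
No choice of $w\in\ker\rho$ makes this determinant odd. The sum of the
four lifts of $w$ is the transfer of a class in $H_1(S^4)=0$. So $c_{12}$
and $c_{34}$ always agree modulo 2 in $H_1(M_1)/H_1(M)$.
\end{remark}

\section{The cubic resolvent and its second homology}
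\label{sec:resolvent}
\subsection{Two inequalities}
Define a symmetric bilinear form $Q_M$ on $\Lambda^2H^1(M;\bbr)$ by
$$Q_M(a\wedge b,\,c\wedge d)=\int_M abcd.$$
Let $q^+(M)$ and $q^-(M)$ be the largest dimensions of subspaces on which
it is positive and negative definite. Clearly $q^-(M)\le b^-(M)$.

\begin{thm}
\label{thm:simple}
If $M$ is a simple 4-fold covering of $S^4$ branched over a surface with
$k$ nodes, then
$$2q^-(M)\le\beta_2(M)+\sigma(M)+\max(k-1,0).$$
In particular, if $k=0$ and $H_*(M;\bbz)$ has no 2-torsion, then
$q^-(M)\le b^+(M)$.
\end{thm}

\begin{thm}
\label{thm:general}
If $M$ is any 4-fold covering of $S^4$ branched over an embedded surface,
then
$$q^+(M)+3q^-(M)\le 2\beta_2(M)+\sigma(M)+4\beta_1(M)+4.$$
\end{thm}

The proofs compare $Y$ with $M$ in three ways. Let $F_2$, $F_3$, $F_{22}$
and $F_4$ be the parts of $F$ whose meridians map to transpositions,
3-cycles, products of two disjoint transpositions, and 4-cycles. Put
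$$Z=F_{22}\cup F_4.$$
For a simple covering $Z$ is empty.

\subsection{Cup products}

\begin{lem}
\label{lem:cup}
There is a linear map $\Lambda^2H^1(M;\bbr)\to H^2(Y;\bbr)$ under which
the intersection form of $Y$ pulls back to $-2Q_M$. Hence
$$b^+(Y)\ge q^-(M)\quad\text{and}\quad b^-(Y)\ge q^+(M).$$
\end{lem}

\begin{proof}
There are four projections $\widehat M\to M$, each of degree 6, and $S_4$
permutes them. For $\xi\in H^j(M;\bbr)$ let $\xi_1,\ldots,\xi_4$ be the
four pullbacks. Their sum is invariant, so it comes from $S^4$. Thus
\begin{equation}
\label{eq:trace}
\xi_1+\xi_2+\xi_3+\xi_4=0\qquad\text{if } 0<j<4.
\end{equation}
Let $\xi$ and $\eta$ have positive degrees adding up to 4. The integrals
of $\xi_1\eta_2$, $\xi_1\eta_3$ and $\xi_1\eta_4$ are equal by symmetry.
Applying (\ref{eq:trace}) to $\eta$, we get
\begin{equation}
\label{eq:mixed}
\int_{\widehat M}\xi_1\eta_1=6\int_M\xi\eta,\qquad
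\int_{\widehat M}\xi_1\eta_2=-2\int_M\xi\eta.
\end{equation}

For $a\in H^1(M;\bbr)$ put $a'=a_1+a_2=-(a_3+a_4)$. An element of $D_4$
either fixes all the classes $a'$ or negates them all. So $a'b'$ is
$D_4$-invariant, and $a\wedge b\mapsto a'b'$ defines a map to
$H^2(Y;\bbr)$.

Expand $a'b'c'd'$ into 16 terms and let $I=\int_Mabcd$. Two terms involve
a single index, and each integrates to $6I$. Each of the other 14 can be
reordered as $\pm\xi_1\eta_2$, where $abcd=\pm\xi\eta$ with the same sign.
By (\ref{eq:mixed}) it integrates to $-2I$. Therefore
$$\int_Y(a'b')(c'd')=\frac18\int_{\widehat M}a'b'c'd'
=\frac{12-28}{8}\,I=-2I.\qedhere$$
\end{proof}

\subsection{Signature}
Let $t\neq1$ belong to a finite group acting smoothly on a closed oriented
4-manifold, preserving orientation, with fixed sets of dimension at most
two. The $G$-signature theorem \cite{as,gordon} states that
$$\operatorname{Sign}(t)=\sum_C e(C)\csc^2\frac{\theta_C}{2}
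-\sum_p\cot\frac{\theta_p}{2}\cot\frac{\theta'_p}{2}.$$
Here $\operatorname{Sign}(t)$ is the difference of the traces of $t$ on
the positive and negative parts of $H^2$. The sums run over the fixed
surfaces and the isolated fixed points, and the angles are those through
which $t$ rotates the normal planes. In the absence of nodes, the next
lemma also follows from Viro's formula~\cite{viro}.

\begin{lem}
\label{lem:signature}
$\sigma(Y)-\sigma(M)=e(F_{22})+\frac34e(F_4)$. Hence
$|\sigma(Y)-\sigma(M)|\le2\beta_1(Z)$.
\end{lem}

\begin{proof}
Apply the theorem to $\widehat M$. The covering associated with an
$S_4$-set has signature $\frac1{24}\sum_t n(t)\operatorname{Sign}(t)$,
where $n(t)$ is the number of elements of the set fixed by $t$. For $Y$,
$M$ and $S^4$ these numbers are as follows.
$$\begin{array}{c|ccccc}
t & 1 & (12) & (123) & (12)(34) & (1234)\\ \hline
Y & 3&1&0&3&1\\
M & 4&2&1&0&0\\
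S^4 & 1&1&1&1&1
\end{array}$$
So in $\sigma(Y)-\sigma(M)+\sigma(S^4)$ the double transpositions have
weight $4/24$, the 4-cycles have weight $2/24$, and all other elements
have weight zero.

The isolated fixed points of these elements lie over the nodes. They have
both angles equal to $\pi$ and contribute nothing. Their fixed surfaces
lie over $Z$. If the meridian of a component $C$ of $Z$ has image of order
$m$, the preimage of $C$ covers it with $24/m$ sheets and has normal Euler
number $24e(C)/m^2$. A point over $F_{22}$ is fixed by one double
transposition, which gives $\frac4{24}\cdot6e(F_{22})$. A point over $F_4$
is fixed by one double transposition and two 4-cycles. Since
$\csc^2(\pi/4)=2$, this gives
$\frac{4+2\cdot2\cdot2}{24}\cdot\frac32e(F_4)$. The formula follows, and
the inequality comes from (\ref{eq:massey}).
\end{proof}

\subsection{Cohomology modulo 2}
In this subsection the coefficients are $\bbf$. An $\bbf[S_4]$-module $A$
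determines a local system on $S^4\setminus F$. Its direct image on $S^4$
is a sheaf whose stalk at $x$ is the space of invariants $A^{H_x}$. For a
permutation module this is the direct image of the constant sheaf on the
associated branched covering. The projection is a finite map, so the sheaf
has the same cohomology as that covering.

Let $P=\bbf^4$ be the permutation module on the letters and $P_0$ the
submodule of vectors with sum zero. The permutation module on the
partitions $12|34$, $13|24$, $14|23$ splits as $\bbf\oplus V$, where $V$
consists of the vectors $(y_1,y_2,y_3)$ with sum zero. Denote the
corresponding sheaves by $\cp$, $\cp_0$ and $\cv$. Then
$$H^*(\cp)=H^*(M),\qquad H^*(S^4)\oplus H^*(\cv)=H^*(Y).$$
There is an equivariant map
$$P_0\to V,\qquad (x_1,x_2,x_3,x_4)\mapsto(x_1+x_2,\ x_1+x_3,\ x_1+x_4),$$
whose kernel consists of the constant vectors. The next table shows the
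effect on stalks of this map and of the sum $P\to\bbf$.
$$\begin{array}{c|c|c|c|c}
H & P^H & \text{sum on }P^H & V^H & \text{image of }P_0^H\\ \hline
1 & P & \text{onto} & V & V^H\\
\langle(12)\rangle & (a,a,b,c) & \text{onto} & (0,y,y) & V^H\\
\langle(123)\rangle & (a,a,a,b) & \text{onto} & 0 & V^H\\
\langle(12),(34)\rangle & (a,a,b,b) & \text{zero} & (0,y,y) & V^H\\
\langle(12)(34)\rangle & (a,a,b,b) & \text{zero} & V & \{y_1=0\}\\
\langle(1234)\rangle & (a,a,a,a) & \text{zero} & (y,0,y) & 0
\end{array}$$

In the last two rows the cokernel of $P_0^H\to V^H$ is $\bbf$, detected by
the coordinate $y_1$. Let $Z'\subset Y$ consist of the points at which
this coordinate is evaluated. Over $F_{22}$ it is the partition into the
cycles of the meridian, and over $F_4$ it is the point where $Y\to S^4$ is
ramified. Thus $Z'$ projects homeomorphically onto $Z$.

Let $E$ be the union of $Z$ and the nodes. Let $\mathcal J$ be the
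constant sheaf on $S^4\setminus E$ extended by zero, so that
$H^*(\mathcal J)=H^*(S^4,E)$. Let $\cv'$ be the image of $\cp_0$ in $\cv$.
The table gives exact sequences
\begin{gather}
0\to\cp_0\to\cp\to\mathcal J\to0, \label{eq:first}\\
0\to\bbf\to\cp_0\to\cv'\to0, \label{eq:second}\\
0\to\cv'\to\cv\to(\bbf)_Z\to0. \label{eq:third}
\end{gather}
The map $H^*(\cv)\to H^*(Z)$ is restriction from $Y$ to $Z'$. Since $S^4$
has no cohomology in degrees 1, 2 and 3, the sequence (\ref{eq:second})
gives
\begin{equation}
\label{eq:iso}
H^i(\cv')\cong H^i(\cp_0)\qquad\text{for } i=1,2.
\end{equation}

\begin{lem}
\label{lem:bettisimple}
For a simple covering with $k$ nodes,
$\beta_2(Y)\le\beta_2(M)+\max(k-1,0)$.
\end{lem}

\begin{proof}
Here $\cv'=\cv$, so $H^2(Y)\cong H^2(\cp_0)$ by (\ref{eq:iso}). From
(\ref{eq:first}) we get an exact sequence
$H^1(S^4,E)\to H^2(\cp_0)\to H^2(M)$. Since $E$ consists of $k$ points,
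the first group has dimension $\max(k-1,0)$.
\end{proof}

\begin{lem}
\label{lem:bettigeneral}
For any covering without nodes,
$$\beta_2(Y)\le\beta_2(M)+2\beta_1(M)+2-\beta_1(Z).$$
\end{lem}

\begin{proof}
If $Z$ is empty, the preceding proof gives $\beta_2(Y)\le\beta_2(M)$.
Suppose that $Z$ has $c\ge1$ components, and put $h=\beta_1(Z)$.

We first show that $[Z']=0$ in $H_2(Y)$. The branch surface $B$ of the
double covering $\widetilde Y\to Y$ is null-homologous, because that
covering gives a class in $H^1(Y\setminus B)$ that is nonzero on every
meridian. By Lemma~\ref{lem:branch}, $B$ consists of the two sheets over
$F_{22}$ not in $Z'$, together with the whole preimage of $F_4$. The
transfer of $[Z]\in H_2(S^4)=0$ is also zero. It is represented by all
three sheets over $F_{22}$ and the unramified sheet over $F_4$, since the
ramified sheet has multiplicity two. The sum of these two cycles is $Z'$.

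It follows that $\langle uv,[Z']\rangle=0$ for all $u,v\in H^1(Y)$. So the
image of $H^1(\cv)\to H^1(Z)$ is isotropic for the nondegenerate cup
product form of $Z$, and has dimension at most $h/2$.

Since $H^0(S^4,Z)=0$, the sequence (\ref{eq:first}) embeds $H^1(\cp_0)$ in
$H^1(M)$. By (\ref{eq:iso}), $\dim H^1(\cv')\le\beta_1(M)$. Put
$r=\dim H^0(\cv)$. Then $Y$ has $r+1$ components, so $r\le2$. From
(\ref{eq:third}) we have the exact sequence
$$H^0(\cv)\to H^0(Z)\to H^1(\cv')\to H^1(\cv)\to H^1(Z),$$
and therefore
\begin{equation}
\label{eq:bone}
c-r\le\beta_1(M),\qquad \beta_1(Y)\le\beta_1(M)-(c-r)+h/2.
\end{equation}

Counting preimages gives
\begin{align*}
\chi(M)&=8-\chi(F_2)-2\chi(F_3)-2\chi(F_{22})-3\chi(F_4),\\
\chi(Y)&=6-\chi(F_2)-2\chi(F_3)-\chi(F_4).
\end{align*}
Thus $\chi(Y)=\chi(M)-2+2(2c-h)$. Both spaces are closed manifolds, so by
duality
$$\beta_2(Y)=\beta_2(M)+2\bigl(\beta_1(Y)-\beta_1(M)\bigr)+4c-2h-2r-2.$$
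By (\ref{eq:bone}) this is at most $\beta_2(M)+2c-2-h$, and
$c\le\beta_1(M)+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
A real Betti number is at most the corresponding mod~2 Betti number. So
Lemma~\ref{lem:cup} gives
\begin{equation}
\label{eq:main}
2q^-(M)\le2b^+(Y)\le\beta_2(Y)+\sigma(Y).
\end{equation}
By Lemma~\ref{lem:signature}, $\sigma(Y)=\sigma(M)$. Now apply
Lemma~\ref{lem:bettisimple}. If there is no 2-torsion, then
$\beta_2(M)+\sigma(M)=2b^+(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Lemma~\ref{lem:cup} gives both (\ref{eq:main}) and
$q^+(M)+q^-(M)\le\beta_2(Y)$. Adding them, we get
$$q^+(M)+3q^-(M)\le2\beta_2(Y)+\sigma(Y).$$
Substitute the bound of Lemma~\ref{lem:bettigeneral} and the bound
$\sigma(Y)\le\sigma(M)+2\beta_1(Z)$ of Lemma~\ref{lem:signature}. The
terms involving $\beta_1(Z)$ cancel.
\end{proof}

Neither inequality restricts a manifold with $H^1(M;\bbr)=0$, and both
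hold for the 4-torus. This leaves a question: is every simply connected
closed 4-manifold a simple 4-fold covering of $S^4$ branched over an
embedded surface?

\section{Examples}
\label{sec:examples}
\subsection{Symmetric squares}
Let $\Sigma$ be a closed Riemann surface of genus $g\ge2$. The quotient
$X_g$ of $\Sigma\times\Sigma$ by the exchange of factors is a smooth
complex surface. Its integral cohomology is torsion free, and its real
cohomology is the invariant part of that of
$\Sigma\times\Sigma$~\cite{macdonald}.

Let $u\in H^2(\Sigma)$ be the orientation class and write
$ab=\omega(a,b)u$ for $a,b\in H^1(\Sigma)$. Then $H^1(X_g;\bbr)$ consists
of the classes $\bar a=a\otimes1+1\otimes a$. The space $H^2(X_g;\bbr)$ is
spanned by $\eta=u\otimes1+1\otimes u$ and the classes
$\lambda(a,b)=a\otimes b-b\otimes a$. We have
$\bar a\bar b=\omega(a,b)\eta+\lambda(a,b)$, and the intersection numbers
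on $X_g$ are
$$\eta^2=1,\qquad \eta\cdot\lambda(a,b)=0,\qquad
\lambda(a,b)\cdot\lambda(c,d)
=\omega(a,d)\omega(b,c)-\omega(a,c)\omega(b,d).$$

Choose a symplectic basis $a_1,b_1,\ldots,a_g,b_g$. The $g$ classes
$\lambda(a_i,b_i)$ are orthogonal and have square $-1$. The other
$2g(g-1)$ classes given by pairs of basis vectors are orthogonal to these
and form $g(g-1)$ hyperbolic planes. Hence
$$b^+(X_g)=g^2-g+1,\qquad b^-(X_g)=g^2.$$
The products of one-dimensional classes span the hyperbolic planes
together with the $g$ classes $\eta+\lambda(a_i,b_i)$. The latter have
intersection matrix $(1-\delta_{ij})$, which has one positive and $g-1$
negative eigenvalues. Hence
$$q^+(X_g)=g^2-g+1,\qquad q^-(X_g)=g^2-1.$$

\begin{thm}
\label{thm:square}
For $g\ge3$, every simple 4-fold covering $X_g\to S^4$ branched over a
nodal surface has at least $2g-2$ nodes. The least degree of a simple
covering $X_g\to S^4$ branched over an embedded surface is five.
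\end{thm}

\begin{proof}
Orient $S^4$ so that the covering has positive degree.
Theorem~\ref{thm:simple} gives
$$\max(k-1,0)\ge2\bigl(q^-(X_g)-b^+(X_g)\bigr)=2g-4>0.$$
So $k\ge2g-3$, and $k$ is even by Proposition~\ref{prop:even}. The second
statement follows from Section~\ref{sub:split} and Theorem~\ref{thm:ip}.
\end{proof}

By Theorem~\ref{thm:realization}, some manifold with the same oriented
real cohomology ring as $X_3$ is a simple 4-fold covering without nodes.
So $\beta_2$ cannot be replaced by the real Betti number in
Theorem~\ref{thm:simple}.

\subsection{An example for arbitrary monodromy}
To violate Theorem~\ref{thm:general} we need the first Betti number to be
small compared with the second. We achieve this by identifying generators
in a connected sum of symmetric squares. Kirk and Livingston~\cite{kl}
used constructions of this kind to find small 4-manifolds with free
abelian fundamental group.

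\begin{thm}
\label{thm:five}
There is a closed connected oriented smooth 4-manifold $M$ such that every
covering $M\to S^4$ branched over an embedded surface, simple or not, has
degree at least five.
\end{thm}

\begin{proof}
Let $A=\{1,\ldots,6\}\times\bbz/29$, a set with 174 elements. For each of
the $N=841$ pairs $(a,b)\in(\bbz/29)^2$ define a \emph{block}
$$\{\,(i,a+ib)\mid 1\le i\le6\,\}\subset A.$$
The blocks cover $A$. Since 29 is prime, two different blocks share at
most one element.

Let $M_0$ be the connected sum of $N$ copies of $X_3$, one for each block.
Send a basis of $H_1(X_3;\bbz)=\bbz^6$ in each copy to the six elements of
its block. This defines a surjection
$\phi\colon H_1(M_0;\bbz)\to\bbz^A$. Let $M$ be obtained from $M_0$ by
surgery on disjoint circles representing a basis of $\ker\phi$. Then
$H_1(M;\bbz)=\bbz^A$, so the homology of $M$ is torsion free. Each surgery
preserves the signature, raises the Euler characteristic by two and lowers
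the first Betti number by one. It therefore preserves the second Betti
number, and
$$\beta_1(M)=174,\qquad\beta_2(M)=16N,\qquad\sigma(M)=-2N.$$

Every class in $H^1(M;\bbr)$ extends over the trace of the surgeries, and
the extension restricts on $M_0$ to its pullback by $\phi$. Fourfold
products agree on the two ends of the trace. So $Q_M$ is the pullback of
the orthogonal sum of $N$ copies of $Q_{X_3}$ under the induced map
$$\Lambda^2\bbr^A\to\bigoplus_{\text{blocks}}\Lambda^2\bbr^6.$$
This map is onto. Indeed, the wedge of two basis vectors from one block
maps to the corresponding basis vector for that block, and to zero for
every other block. Hence $q^+(M)=7N$ and $q^-(M)=8N$.

If $M$ were a 4-fold covering branched over an embedded surface,
Theorem~\ref{thm:general} would give $31N\le30N+700$. This is false for
$N=841$. Smaller degrees are excluded by Section~\ref{sub:split}.
\end{proof}

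\end{document}
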